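\documentclass[11pt,oneside]{amsart}
\usepackage{geometry,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\W}{\mathcal W}
\newcommand{\LL}{\mathcal L}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\Q}{\mathcal Q}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\eps}{\varepsilon}
\newcommand{\Up}{\Upsilon}
\newcommand{\SL}{\mathrm{SL}_2(\R)}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator*{\avg}{avg}

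\begin{document}
\title{Spectral gaps at all frequencies for random covers of Schottky surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=\Gamma\backslash\mathbb H$ be a non-elementary convex co-compact
hyperbolic surface of infinite area, let $\delta$ be the dimension of its limit
set, and let $X_n$ be a uniformly random cover of degree $n$. We prove that for
every $\sigma>\delta/2$, with probability $1-O(1/n)$, the surface $X_n$ has no
new resonance in the entire half-plane $\re s\ge\sigma$. For all but finitely
many $\sigma\in(\delta/2,\delta)$ we find the exact order of the probability of
failure. It is $n^{-k}$, where $k+1$ is the least rank of a subgroup of $\Gamma$
with critical exponent greater than $\sigma$. The main ingredient is a
deterministic theorem: the resonances with $\re s\ge\sigma$ of all finite covers
of $X$ lie in one compact set.
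\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The results of this paper are modelled on two facts about random graphs. Build a
$2r$-regular graph from $r$ independent uniform permutations of $n$ points.
Friedman \cite{Fri} proved that, with probability tending to one, all non-trivial
eigenvalues have modulus at most $2\sqrt{2r-1}+\eps$. Chen, Garza-Vargas, Tropp
and van Handel \cite{CGTV} showed that the probability of exceeding a given
threshold has order $n^{-k}$, where $k$ rises in steps with the threshold and is
dictated by small dense subgraphs. Both facts concern the whole spectrum. A
hyperbolic surface of infinite area has resonances at arbitrarily high
frequencies, and the analogue of Friedman's theorem in \cite{CMN} covers a
bounded range of frequencies only. We prove analogues of both facts with no such
restriction.

Fix a connected, non-elementary, non-compact, convex co-compact hyperbolic
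surface $X=\Gamma\backslash\mathbb H$. The group $\Gamma\subset\SL$ is a Schottky
group, free of rank $r\ge2$. Its limit set $\Lambda\subset\R$ has Hausdorff
dimension $\delta\in(0,1)$. Following Magee and Naud \cite{MN20}, choose a
homomorphism $\phi_n:\Gamma\to S_n$ uniformly at random and let
$X_n=\Gamma\backslash(\mathbb H\times\{1,\dots,n\})$ be the associated cover.
The \emph{resonances} of a surface are the poles of the meromorphic continuation
of $(\Delta-s(1-s))^{-1}$. A resonance of $X_n$ is \emph{new} if its multiplicity
for $X_n$ exceeds its multiplicity for $X$. Put
\[
p_n(\sigma)=\PP\big(X_n\text{ has a new resonance $s$ with }\re s\ge\sigma\big).
\]
No condition is imposed on $\im s$. Our main theorem is the following.

\begin{thm}\label{thm:main}
For every $\sigma>\delta/2$ we have $p_n(\sigma)=O(1/n)$.
\end{thm}

\begin{rem}
The main theorem of \cite{MN20} excludes new resonances, with probability tending
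to one, from a fixed rectangle in $\re s>3\delta/4$. Calder\'on, Magee and Naud
\cite{CMN} do so for a fixed compact subset of $\re s>\delta/2$.
\end{rem}

For a subgroup $H\le\Gamma$ let $\delta(H)$ be the exponent of convergence of
$\sum_{\gamma\in H}e^{-s\,d(i,\gamma i)}$, and set
\[
\delta_k=\sup\{\delta(H):H\le\Gamma\text{ has rank at most }k\}.
\]
Thus $0=\delta_1\le\delta_2\le\dots\le\delta_r=\delta$. These numbers determine
the rate in Theorem \ref{thm:main}.

\begin{thm}\label{thm:stair}
Let $1\le k\le r-1$ and $\max(\delta/2,\delta_k)<\sigma<\delta_{k+1}$. There are
$c,C>0$ such that for all large $n$
\[
c\,n^{-k}\le p_n(\sigma)\le C\,n^{-k}.
\]
\end{thm}

\begin{rem}
If $X$ is a pair of pants or a one-holed torus, then $r=2$, and $p_n(\sigma)$ has
order exactly $1/n$ for every $\sigma\in(\delta/2,\delta)$.
\end{rem}

High frequencies are handled without randomness. Write $Z_{X,\rho}$ for the
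Selberg zeta function of $X$ twisted by a representation $\rho$.

\begin{thm}\label{thm:high}
For every $\sigma>\delta/2$ there is $T=T(X,\sigma)$ such that, for every
finite-dimensional unitary representation $\rho$ of $\Gamma$, the function
$Z_{X,\rho}$ has no zero with $\re s\ge\sigma$ and $|\im s|\ge T$. In particular
no finite cover of $X$ has a resonance in this region.
\end{thm}

\begin{rem}
In \cite[Thm.~1.10]{MN20} this is proved for some unspecified $\sigma<\delta$.
For trivial $\rho$, Theorem \ref{thm:high} gives the finiteness assertion in the
conjecture of Jakobson and Naud \cite{JN}. For Theorem \ref{thm:main} it is
essential that $T$ does not depend on $\rho$.
\end{rem}

Let $\mathrm{gap}(Y)$ be the infimum of $\delta-\re s$ over the resonances of a
cover $Y$ of $X$, with one copy of $s=\delta$ removed. Theorem \ref{thm:main}
gives at once:

\begin{cor}
For every $\eps>0$, with probability $1-O(1/n)$,
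\[
\min(\mathrm{gap}(X),\delta/2-\eps)\le\mathrm{gap}(X_n)\le\mathrm{gap}(X).
\]
\end{cor}

Theorem \ref{thm:high} rests on an uncertainty principle. Let $\G$ be the set of
$g\in\SL$ such that $g\Lambda$ contains $\infty$ or has diameter at least $1$.
For $R\ge1$, call a non-empty set $E\subset\R$ \emph{$R$-admissible} if it is
$R^{-1}$-separated, has diameter at most $2$, and lies in $g\Lambda$ for some
$g\in\G$. Put
\[
M_R(E,F)=(e^{iRxy})_{y\in F,\,x\in E}:\ell^2(E)\to\ell^2(F).
\]

\begin{thm}\label{thm:fup}
For every $\eps>0$ there is $C$ such that $\|M_R(E,F)\|\le CR^{\delta/2+\eps}$
for all $R\ge1$ and all $R$-admissible sets $E,F$.
\end{thm}

The exponent is optimal, since one column already has norm $|F|^{1/2}$, which can
be of order $R^{\delta/2}$.

\begin{rem}
The proofs give no explicit value for $T$. We make no claim about $p_n(\sigma)$
for $\sigma\le\delta/2$, nor about its exact order when $\sigma$ is one of the
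$\delta_k$. The threshold $\delta/2$ is the one predicted in \cite{JN}.
\end{rem}

\subsection{Prior work}

\textbf{Bounded frequencies.} The threshold $\delta/2$ on compact sets is due to
Magee and Naud \cite{MN21} and Calder\'on, Magee and Naud \cite{CMN}. They use
the strong convergence of random permutations, proved by Bordenave and Collins
\cite{BC}. We take from \cite{CMN} the idea of treating a fixed power of the
transfer operator as a polynomial in random permutations.

\textbf{High frequencies.} For a single surface, a strip beyond $\re s=\delta$
with finitely many resonances was found by Naud \cite{Naud}, and made to depend
only on $\delta$ by Bourgain and Dyatlov \cite{BD17}. In \cite{BD18} they found
such a strip beyond $\re s=\frac12$, using the fractal uncertainty principle
introduced by Dyatlov and Zahl \cite{DZa}. Cohen and Dyatlov \cite{CD} recently
obtained finiteness in $\re s>\frac1{10}+\frac34\delta+\eps$ for
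$\frac25<\delta<\frac8{15}$. That an uncertainty principle gives a gap directly
through transfer operators was shown by Dyatlov and Zworski \cite{DZw}.

\textbf{Tail probabilities.} The staircase theorem of \cite{CGTV} builds on
Friedman's tangles \cite{Fri} and on Puder's work \cite{Pud}. Parraud \cite{Par}
extended it to norms of polynomials with non-negative coefficients. Theorem
\ref{thm:stair} is a counterpart for a non-self-adjoint problem on an unbounded
domain.

\subsection{Overview of proofs and paper organization}

\textbf{Theorem \ref{thm:fup}} occupies \S\S\ref{sec:fourier}--\ref{sec:fup}.
Suppose the norms grow like $R^\beta$ with $\beta>\delta/2$. The matrix
$M_{R_1R_2}$ factors through matrices of types $M_{R_1}$ and $M_{R_2}$, with a
diagonal phase in between. For discrete Cantor sets this is the
submultiplicativity of Dyatlov and Jin \cite{DJ}. We study a high Schatten norm
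divided by a power of $|F|$. The normalization ensures that, in a nearly extremal
pair $(E,F)$, many small pieces of $E$ are nearly extremal against \emph{one}
fixed set. These pieces are M\"obius images of $\Lambda$, and the discreteness of
$\Gamma$ keeps the M\"obius maps apart. On the other hand, a small M\"obius
perturbation changes only the diagonal phase. The Araki--Lieb--Thirring
inequality turns this change into an oscillatory sum, which cancels for most
perturbations. This is a contradiction.

The cancellation comes from Shmerkin's inverse theorem. The plan of playing an
extremal exponent against an inverse theorem and a separation property is also
that of Shmerkin \cite{Shm} and, for entropy, of Hochman \cite{Hoc}. Lemma
\ref{lem:flat} is a variant of the flattening arguments in \cite{RS,Kha}.

\textbf{Theorem \ref{thm:high}} follows in \S\ref{sec:high} by sampling an
eigenfunction of the transfer operator at scale $|\im s|^{-1}$.

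\textbf{Theorems \ref{thm:main} and \ref{thm:stair}} are then questions about a
compact set. In \S\ref{sec:prob} we bound the expected number of large singular
values of a power of the transfer operator, using the expansion of \cite{CGTV}
and a weighted version of Puder's count of words. In \S\ref{sec:end} we show that
a subgroup $H$ fixing a sheet of the cover forces a new resonance.

\subsection{Notation}

We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ for
$A\lesssim B\lesssim A$. Constants may depend on $\Gamma$ and on parameters
already fixed, but never on a representation or an admissible set. The same holds
for $o(1)$ terms. The Schatten $p$-norm is $\|\cdot\|_p$, and $\avg$ is the
average over a finite set.

\section{Preliminaries}

\subsection{Words and estimates for derivatives}

We keep the notation of \cite[\S2]{MN20}. For $a\in\{1,\dots,2r\}$ put
$\bar a=a+r\bmod 2r$. There are open discs $D_a$, centered on $\R$ and with
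disjoint closures, such that the generator $\gamma_a=\gamma_{\bar a}^{-1}$ maps
the complement of $D_{\bar a}$ onto $\overline{D_a}$. Let $\W_\ell$ be the set of
reduced words $\ba=a_1\cdots a_\ell$, let
$\gamma_\ba=\gamma_{a_1}\cdots\gamma_{a_\ell}$, and let $\bar\ba$ be the word of
$\gamma_\ba^{-1}$. We write $\ba\to\bb$ if $\ba\bb$ is reduced. Put
$I_\ba=\gamma_{a_1}\cdots\gamma_{a_{\ell-1}}(D_{a_\ell}\cap\R)$,
$\Up_\ba=|I_\ba|$ and $\Up_\emptyset=1$. By \cite[\S3]{MN20} there is $\theta<1$
such that
\begin{gather}
\Up_{\ba\bb}\asymp\Up_\ba\Up_\bb\quad(\ba\to\bb),\qquad
\Up_{\bar\ba}\asymp\Up_\ba,\qquad\Up_\ba\lesssim\theta^{|\ba|},\label{eq:mult}\\
|\gamma_\ba'(z)|\asymp\Up_\ba\quad(\ba\to b,\ z\in D_b).\label{eq:deriv}
\end{gather}
Moreover $\sum_{\ba\in\W_\ell}\Up_\ba^\sigma$ decays exponentially in $\ell$ if
$\sigma>\delta$, and for $\tau\le1$ the set $\Lambda$ is covered by
$O(\tau^{-\delta})$ intervals of length $\tau$.

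Two intervals $I_\ba$ are nested or disjoint. So \eqref{eq:mult} gives the
\emph{bounded overlap property}: an interval of length $O(\tau)$ meets $O(1)$ of
the $I_\ba$ with $\Up_\ba\asymp\tau$. Finally, \eqref{eq:deriv} gives
$\Up_\ba\asymp e^{-d(i,\gamma_\ba i)}$, so $\delta(H)$ is the exponent of
convergence of $\sum_{\gamma_\ba\in H}\Up_\ba^s$.

\subsection{Transfer operators and zeta functions}

Let $\mathcal H$ be the Bergman space of $\bigcup_aD_a$, and let $\rho$ be a
unitary representation of $\Gamma$ on a finite-dimensional space $V$. On
$\mathcal H\otimes V$ define the compact operator
\[
\LL_{s,\rho}f(z)=\sum_{a\to b}\gamma_a'(z)^s\rho(\gamma_a^{-1})f(\gamma_az),
\qquad z\in D_b.
\]
Let $\rho_n^0$ be the representation given by $\phi_n$ on the vectors of sum zero
in $\C^n$. The following facts are collected in
\cite[Thm.~2.2, Lemma 4.3, Prop.~4.4]{MN20}. The zeros of $Z_{X,\rho}$ are the
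$s$ for which $1$ is an eigenvalue of $\LL_{s,\rho}$, and none has $\re s>\delta$.
In $\re s>0$, the resonances of the cover defined by a permutation representation
$\rho$ are the zeros of $Z_{X,\rho}$, and the new resonances of $X_n$ are the
zeros of $Z_{X,\rho_n^0}$.

We iterate the operator in two ways. First, for $\ell\ge1$,
\begin{equation}\label{eq:power}
\LL_{s,\rho}^\ell=\sum_{\ba\in\W_\ell}K_{\ba,s}\otimes\rho(\gamma_\ba^{-1}),
\qquad\|K_{\ba,s}\|\lesssim\Up_\ba^{\re s},
\end{equation}
locally uniformly in $s$ and uniformly in $\ell$. Here
$K_{\ba,s}f=(\gamma_\ba')^sf\circ\gamma_\ba$ on $D_b$ if $\ba\to b$, and
$K_{\ba,s}f=0$ on the remaining disc. These operators are compact and entire in
$s$. The bound follows from \eqref{eq:deriv}, because $\gamma_\ba(D_b)$ lies in a
fixed compact subset of $\bigcup_aD_a$.

Second, for small $\tau$ there are finite sets $\W(\tau,b)$ of non-empty words
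$\ba\to b$ with $\Up_\ba\asymp\tau$, such that $\LL_{s,\rho}f=f$ implies
\begin{equation}\label{eq:refined}
f(z)=\sum_{\ba\in\W(\tau,b)}\gamma_\ba'(z)^s\rho(\gamma_\ba^{-1})f(\gamma_\ba z),
\qquad z\in D_b.
\end{equation}
This is \cite[Lemma 4.5]{MN20}. It comes from substituting the equation into
itself, so the sets do not depend on $s$ or $\rho$.

\section{Estimates for Fourier matrices}\label{sec:fourier}

The set $\G$ is preserved by right multiplication by $\Gamma$, and by left
multiplication by the maps $u\mapsto\lambda u+x$ with $\lambda\ge1$. Translates
and non-empty subsets of admissible sets are admissible. Translating $E$ or $F$
does not change the singular values of $M_R(E,F)$.

\begin{lem}\label{lem:compact}
There is a compact set $\K\subset\SL$ such that $g\Gamma$ meets $\K$ whenever
$g\in\G$ and $0\in g\Lambda$. Every $R$-admissible set has $O(R^\delta)$ elements.
\end{lem}

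\begin{proof}
The set $g\Lambda$ contains $0$ and a point of modulus at least $1/2$. The
geodesic joining them passes within bounded distance of $i$. So $g^{-1}i$ is
within bounded distance of the convex hull of $\Lambda$, and hence of $\Gamma i$.
This is the first claim. The second follows after a translation, since the
elements of $\K$ are uniformly bi-Lipschitz in the spherical metric.
\end{proof}

\begin{lem}\label{lem:multiplier}
If $u_y,v_x\in\C$ satisfy $|u_y|\le C_1$ and $|v_x|\le C_2$, then
$\|(M_{yx}e^{iu_yv_x})\|\le e^{C_1C_2}\|M\|$ for every matrix $M$. This holds for
the operator norm and for every Schatten norm.
\end{lem}

\begin{proof}
The matrix equals
$\sum_p\frac{i^p}{p!}\operatorname{diag}(u)^pM\operatorname{diag}(v)^p$.
\end{proof}

In particular, for bounded $E$ and $F$, moving their points by $O(1/R)$ in $\C$
increases these norms by at most a constant factor. So does repeating rows or
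columns $O(1)$ times.

Let $R=R_1R_2$ with $R_1,R_2\ge1$, and let $E,F$ be $R$-admissible. A
\emph{splitting} of $E$ consists of an $R_2$-admissible set $E^\flat$ and
$R_1$-admissible sets $E_x\subset[-1,1]$, for $x\in E^\flat$, such that $E$ is
the disjoint union of the \emph{cells} $x+E_x/R_2$. To obtain one, take a maximal
$R_2^{-1}$-separated subset $E^\flat\subset E$ and assign each point of $E$ to a
nearest point of $E^\flat$. We always split in this way, except that a subset of
$E$ may inherit the splitting of $E$. We split $F$ with $R_1$ and $R_2$
exchanged, into cells $y+F_y/R_1$. Since
\[
R(x+u/R_2)(y+v/R_1)=Rxy+R_1uy+R_2xv+uv,
\]
the matrix $M_R(E,F)$ is the entrywise product of $(e^{iuv})$ and $VDU$, where
\begin{equation}\label{eq:factor}
U=\bigoplus_{x\in E^\flat}M_{R_1}(E_x,F^\flat),\qquad
D=\operatorname{diag}(e^{iRxy}),\qquad
V=\bigoplus_{y\in F^\flat}M_{R_2}(E^\flat,F_y).
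\end{equation}
Here $U$ maps $\ell^2(E)$ to $\ell^2(E^\flat\times F^\flat)$, the matrix $D$ acts
on the latter space, and $V$ maps it to $\ell^2(F)$.

Put $N_R(E)=\sup_F\|M_R(E,F)\|$ and $N(R)=\sup_EN_R(E)$, the suprema being over
$R$-admissible sets. Lemma \ref{lem:multiplier} and the Hilbert--Schmidt bound
give
\begin{equation}\label{eq:sub}
N_R(E)\le e\,N_{R_2}(E^\flat)\max_xN_{R_1}(E_x),\qquad
N_R(E)\lesssim|E|^{1/2}R^{\delta/2}.
\end{equation}
Let $\beta=\limsup_{R\to\infty}\log N(R)/\log R\le\delta$. Theorem \ref{thm:fup}
says that $\beta\le\delta/2$. \emph{Until the end of \S\ref{sec:fup} we assume,
for a contradiction, that}
\[
\eta:=\beta-\delta/2>0.
\]

If $E$ is $L$-admissible, call $v\in\ell^2(E)$ \emph{$c$-extremal} if
\begin{equation}\label{eq:extremal}
\|1_{E'}v\|\le L^{c-\beta}N_L(E')\|v\|\qquad\text{for all non-empty }E'\subset E.
\end{equation}
This holds if $v$ is in the span of the right singular vectors of some
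$M=M_L(E,F)$ with singular values at least $L^{\beta-c}$. Indeed, then $v=M^*w$
with $\|w\|\le L^{c-\beta}\|v\|$. By transposition the same is true of left
singular vectors. Extension by zero to a larger admissible set preserves the
property.

If $I$ is an interval of length $O(L^{-1/8})$, then \eqref{eq:sub} with
$R_2=L^{1/8}$ gives $N_L(E\cap I)\le L^{\beta-\eta/8+o(1)}$. So for $c\le\eta/32$
and large $L$, every $c$-extremal vector satisfies
\begin{equation}\label{eq:noncon}
\|1_Iv\|^2\le L^{-\eta/8}\|v\|^2.
\end{equation}

\section{Flattening of extremal vectors}\label{sec:flat}

We use the following part of the case $q=2$ of \cite[Thm.~2.1]{Shm}; see also
\cite[Thm.~2.2]{RS}. For a finitely supported measure,
$\|\mu\|_2^2=\sum_x\mu(x)^2$.

\begin{thm}[Shmerkin]\label{thm:inverse}
Given $\vartheta>0$ and $D_0$, there are an integer $D\ge D_0$ and
$\vartheta'>0$ such that the following holds for large $\ell$ and $j=\ell D$. Let
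$\mu,\nu$ be probability measures on $2^{-j}\Z\cap[0,\frac12)$ with
$\|\mu*\nu\|_2\ge2^{-\vartheta'j}\|\mu\|_2$. Then there are
$B\subset\operatorname{supp}\nu$, $t\in2^{-j}\Z$ and
$\mathcal S\subset\{0,\dots,\ell-1\}$ with
\[
\nu(B)\ge2^{-\vartheta j},\qquad D|\mathcal S|\le\log_2\|\mu\|_2^{-2}+\vartheta j,
\]
such that for $s\in\{0,\dots,\ell-1\}\setminus\mathcal S$, the part of $B+t$ in
any dyadic interval of length $2^{-sD}$ lies in one dyadic interval of length
$2^{-(s+1)D}$.
\end{thm}

Write $\widehat\nu(\xi)=\int e^{i\xi x}d\nu(x)$.

\begin{lem}\label{lem:flat}
Let $0<\eps<1$ and $a=\eps\eta/40$. There is $a'>0$ such that for fixed $C$ and
large $R$, every probability measure $\nu$ on an $R$-admissible set $E$ satisfies
one of the following.
\begin{enumerate}
\item The set $\{\xi:|\xi|\le CR,\ |\widehat\nu(\xi)|\ge R^{-a'}\}$ is covered by
at most $R^\eps$ intervals of length $1$.
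\item There is $E'\subset E$ with $\nu(E')\ge R^{-a}$ and
$N_R(E')\le R^{\beta-10a}$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:sub} and the definition of $\beta$, we can choose $D_0$ so that for
$D\ge D_0$
\begin{equation}\label{eq:window}
eN(2^D)\le2^{D(\beta+a)},\qquad
eN_{2^D}(E'')\le2^{D(\beta+a-\eta)}\quad\text{if }|E''|\le3.
\end{equation}
Take $D,\vartheta'$ from Theorem \ref{thm:inverse} with $\vartheta=a/2$. Put
$p_0=\lceil1/\vartheta'\rceil$, $a'=\eps/(8p_0+4)$ and $C_0=8p_0$. Translate $E$
into $[0,2]$, and choose $j=\ell D$ with $1/R\le C_02^{-j}<2^D/R$. Let $\nu_0$ be
the image of $\nu$ under $x\mapsto x/C_0$, rounded down to $2^{-j}\Z$.

Suppose (1) fails, and let $1\le p\le p_0$. Since $\widehat\nu$ is $2$-Lipschitz,
\[
R^{\eps-(2p+1)a'}\lesssim\int_{|\xi|\le2CR}|\widehat\nu(\xi)|^{2p}d\xi
\lesssim R\,(\nu^{*p}\times\nu^{*p})\{|x-x'|\le1/R\}\lesssim R\|\nu_0^{*p}\|_2^2.
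\]
The middle inequality follows by integrating against a Fej\'er kernel. The last
follows from Cauchy--Schwarz, since rounding moves a sum of $p$ points by $O(1)$
grid steps. Hence $\|\nu_0^{*p}\|_2^2\ge R^{-1+\eps/2}$.

All the norms $\|\nu_0^{*p}\|_2$ with $p\le p_0+1$ lie in $[2^{-j/2},1]$. So some
$p\le p_0$ has $\|\nu_0^{*p}*\nu_0\|_2\ge2^{-\vartheta'j}\|\nu_0^{*p}\|_2$. Apply
Theorem \ref{thm:inverse} to $\nu_0^{*p}$ and $\nu_0$, and let $E'\subset E$ be
the preimage of $B$. For large $R$ we get $\nu(E')\ge R^{-a}$ and
$\ell-|\mathcal S|\ge\eps\ell/3$.

Put $\varrho_s=C_02^{-sD}$. Split $E'$ at scale $\varrho_\ell$, then split the
resulting subset at scale $\varrho_{\ell-1}$, and continue as long as
$\varrho_s\le1$. At scale $\varrho_s$, with $s<\ell$, a cell is a
$\varrho_{s+1}$-separated subset of $E'$ of diameter less than $2\varrho_s$. If
$s\notin\mathcal S$, it therefore has at most three points. The first and last
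stages contribute bounded factors. So \eqref{eq:sub} and \eqref{eq:window} give
$N_R(E')\lesssim R^{\beta+a-\eps\eta/3}$, which implies (2).
\end{proof}

For $\omega\in\R^2$ put $q_\omega(x)=\omega_1x+\omega_2x^2$.

\begin{prop}\label{prop:quad}
For $0<\eps<1$ there is $c\in(0,\eta/32]$ such that the following holds for fixed
$C$ and large $L$. Let $E\subset[-C,C]$ be $L$-admissible and let $v\in\ell^2(E)$
be $c$-extremal. Let $\Omega\subset\R^2$ be $L^{5/8}$-separated, with
$|\Omega|\ge L^\eps$ and $|\omega|\le CL$ on $\Omega$. Then for all
$h\in\ell^2(E)$
\[
\avg_{\omega\in\Omega}\Big|\sum_{x\in E}v(x)h(x)e^{iq_\omega(x)}\Big|
\le L^{-c}\|v\|\|h\|.
\]
\end{prop}

\begin{proof}
Assume $\|v\|=1$. It suffices to show $\|K\|\le L^{-c}$ for the matrix
$K=(|\Omega|^{-1/2}e^{iq_\omega(x)}v(x))_{\omega,x}$. Split $E$ with
$R_1=R_2=R=L^{1/2}$. For $x\in E^\flat$ let $m_x$ be the $|v|^2$-mass of its
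cell. If $m_x>0$, let $\nu_x$ be the corresponding probability measure on $E_x$.
We have
\[
q_\omega(x+u/R)=q_\omega(x)+\xi_x(\omega)u+\omega_2u^2/L,\qquad
\xi_x(\omega)=(\omega_1+2\omega_2x)/R=O(R).
\]
Put $K_x=(|\Omega|^{-1/2}e^{i\xi_x(\omega)u}\nu_x(u)^{1/2})_{\omega,u}$. Lemma
\ref{lem:multiplier} gives $\|K\|^2\lesssim\sum_xm_x\|K_x\|^2$. Hence
\[
\|K\|^4\lesssim\sum_xm_x\|K_xK_x^*\|_2^2
=\sum_xm_x\avg_{\omega,\omega'}
\big|\widehat\nu_x(\xi_x(\omega)-\xi_x(\omega'))\big|^2.
\]
Apply Lemma \ref{lem:flat} to each $\nu_x$, with $\eps_1=\min(\eps,\eta/8)$ in
place of $\eps$. Let $a,a'$ be its constants, and take
$c=\frac18\min(a,a',\eps_1/2)$.

First consider the $x$ for which (2) holds, and let $m_*$ be their total mass.
The sets given by (2) assemble to a set $E'\subset E$ with
$N_L(E')\le L^{\beta-5a+o(1)}$, by \eqref{eq:sub}. Then \eqref{eq:extremal} gives
$R^{-a}m_*\le L^{2c-10a+o(1)}$. So $m_*\le L^{-a}$.

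For the other $x$, alternative (1) holds. Let $\pi_x$ be the proportion of pairs
with $|\xi_x(\omega)-\xi_x(\omega')|\le1$. By Cauchy--Schwarz, the proportion for
which this difference lies in any given unit interval is $O(\pi_x)$. So the
average over $\omega,\omega'$ is $O(R^{-2a'}+R^{\eps_1}\pi_x)$.

Let $\Delta=\omega-\omega'\ne0$. If $|\Delta_1+2\Delta_2x|\le R$ for some
$x\in[-C,C]$, then $|\Delta_2|\gtrsim L^{5/8}$, and all such $x$ lie in an
interval of length $O(L^{-1/8})$. Thus \eqref{eq:noncon} gives
$\sum_xm_x\pi_x\le L^{-\eps}+L^{-\eta/8}\le2L^{-\eps_1}$. Altogether
$\|K\|^4\lesssim L^{-a}+L^{-a'}+L^{-\eps_1/2}\lesssim L^{-8c}$.
\end{proof}

\section{Proof of Theorem \ref{thm:fup}}\label{sec:fup}

We fix constants in the following order. Let $J\ge1$ be an integer with
$(8/9)^J\le\eta/4$, and put $\eps=\eta/(2J)$. Let $c$ be given by Proposition
\ref{prop:quad}. Let $m$ be an even integer with $mc\ge3$, so that $m\eta\ge96$.
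Define
\[
T_R(E,F)=\|M_R(E,F)\|_{2m}^{2m},\qquad
\Psi(R)=\sup_{E,F}\frac{T_R(E,F)}{|F|^2},\qquad
\psi=\limsup_{R\to\infty}\frac{\log\Psi(R)}{\log R},
\]
the supremum being over $R$-admissible sets. By Lemma \ref{lem:compact}, $\psi$
is finite and
\begin{equation}\label{eq:psi}
2m\beta\le\psi+2.
\end{equation}
We will contradict the definition of $\psi$.

\subsection{Splitting the Schatten norm}

For positive semidefinite matrices $A,B$, the Araki--Lieb--Thirring inequality
\cite{Ara} gives
\begin{equation}\label{eq:ALT}
\Tr(AB)^m\le\Tr(A^{m/2}B^{m/2})^2\le\Tr(A^mB^m).
\end{equation}
Call a splitting of $F$ \emph{balanced} if the numbers $|F_y|$ are within a
factor $2$ of each other. In that case
\begin{equation}\label{eq:balanced}
|F^\flat|\sum_y|F_y|^2\le4|F|^2.
\end{equation}
Grouping cells by size divides any $F$ into $O(\log2R)$ balanced parts. By the
triangle inequality for $\|\cdot\|_{2m}$, we may assume that splittings are
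balanced, at the cost of a factor $R^{o(1)}$.

\begin{lem}\label{lem:split}
In the setting of \eqref{eq:factor} put
$\lambda=(\Psi(R_1)\max_xT_{R_1}(E_x,F^\flat))^{1/2}$, so that
$\lambda\le\Psi(R_1)|F^\flat|$. Then $U$ is a sum of $O(\log2R)$ matrices $U_j$,
each obtained from $U$ by replacing some rows by zero, such that all diagonal
entries of $(U_jU_j^*)^m$ are at most $2\lambda$. Moreover
\begin{equation}\label{eq:schatten}
T_R(E,F)\le R^{o(1)}\lambda\sum_{y\in F^\flat}T_{R_2}(E^\flat,F_y).
\end{equation}
\end{lem}

\begin{proof}
Fix $x$. For $F'\subset F^\flat$ let $A(F')=M_{R_1}(E_x,F')M_{R_1}(E_x,F')^*$, a
principal submatrix of $A(F^\flat)$. Then
\[
\Tr A(F')^m\le\min\big(\Psi(R_1)|F'|^2,\,T_{R_1}(E_x,F^\flat)\big)\le\lambda|F'|.
\]
Deleting a point $y$ from $F'$ lowers $\Tr A(F')^m$ by at least $A(F')^m(y,y)$.
This follows from the inequality $\langle Af,f\rangle^m\le\langle A^mf,f\rangle$
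for unit vectors $f$, applied to an eigenbasis of the smaller matrix.

Starting from $F^\flat$, delete points one at a time as long as the current
$A(F')^m$ has a diagonal entry above $2\lambda$. Fewer than half of the points
are deleted. Set the survivors aside and repeat with the deleted points. This
partitions $F^\flat$ into at most $1+\log_2|F^\flat|$ sets $F'$ for which the
diagonal of $A(F')^m$ is at most $2\lambda$. Let $U_j$ retain the $j$th of these
sets in each block.

Now put $A=U_jU_j^*$ and $B=D^*V^*VD$. The first is block diagonal in $x$, and
the second is block diagonal in $y$. Hence \eqref{eq:ALT} gives
\[
\|VDU_j\|_{2m}^{2m}=\Tr(AB)^m\le\sum_{z\in E^\flat\times F^\flat}A^m(z,z)B^m(z,z)
\le2\lambda\Tr B^m.
\]
Summing over $j$ and using Lemma \ref{lem:multiplier} proves \eqref{eq:schatten}.
\end{proof}

\subsection{Averaging over M\"obius perturbations}

For $g\in\SL$ let $w(g)\in\R^2$ be its bottom row.

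\begin{prop}\label{prop:avg}
Let $L$ be large and $R\ge L^2$. Let $\G'\subset\K\cap\G$ have at least $L^\eps$
elements, with
\[
L^{-9/8}\le|w(g)-w(g')|\le2/L\qquad\text{for distinct }g,g'\in\G'.
\]
For $g\in\G'$ let $E(g)\subset g\Lambda\cap[-1,1]$ be $R$-admissible. Then every
$R$-admissible $F$ satisfies
\[
\avg_{g\in\G'}T_R(E(g),F)\le R^{\psi+o(1)}L^{-c}|F|^2.
\]
\end{prop}

\begin{proof}
Split with $R_2=L^2$, using the same balanced splitting of $F$ for all $g$. By
\eqref{eq:schatten},
\[
T_R(E(g),F)\le R^{o(1)}\Psi(R/L^2)|F^\flat|\sum_yT_{L^2}(E(g)^\flat,F_y).
\]
In view of \eqref{eq:balanced}, it is enough to treat $R=L^2$. Translate $F$ into
$[-1,1]$.

\emph{Step 1: only the diagonal factor depends on $g$.} Fix $g_0\in\G'$. The
matrix $k_g=gg_0^{-1}$ is bounded, and its bottom row is
$(\kappa,d)=(0,1)+O(1/L)$. For bounded $x$,
\[
k_g(x)=k_g(0)+\frac{x}{d(\kappa x+d)}=k_g(0)+x+L^{-2}q_{\omega(g)}(x)+O(L^{-2}),
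\]
where $\omega(g)=-L^2(2d-2,\kappa)$. The vectors $\omega(g)$ are $O(L)$, and their
mutual distances are $\gtrsim L^{7/8}$.

The sets $k_g^{-1}E(g)$ lie in $g_0\Lambda\cap[-C,C]$ for a fixed $C$. Let $E_*$
be a maximal $L^{-2}$-separated subset of $g_0\Lambda\cap[-C,C]$. Each point of
$E(g)$ is within $O(L^{-2})$ of $k_g(x)$ for some $x\in E_*$, and each $x$ is used
$O(1)$ times. Cut $E_*$ into $O(1)$ admissible sets. By Lemma
\ref{lem:multiplier}, it suffices to bound, for each of these sets $E$, the
average of
\[
\big\|(e^{i\varphi_g(x)y})_{y\in F,\,x\in E}\big\|_{2m}^{2m},\qquad
\varphi_g(x)=L^2x+q_{\omega(g)}(x).
\]
Split $E$ and $F$ with $R_1=R_2=L$, the splitting of $F$ being balanced. For
$\tilde x=x+u/L$, $\tilde y=y+v/L$ and $q=q_{\omega(g)}$ we have
\[
q(\tilde x)\tilde y=q(x)y+(q(\tilde x)-q(x))\tilde y+(q(x)/L)v.
\]
Each of the last two terms is a bounded function of $\tilde x$ times a bounded
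function of $\tilde y$. So by Lemma \ref{lem:multiplier} it suffices to bound the
average of $\|VD_gU\|_{2m}^{2m}$. Here $D_g=\operatorname{diag}(e^{i\varphi_g(x)y})$,
and $U,V$ are as in \eqref{eq:factor} and do not depend on $g$. We may replace $U$
by one of the $U_j$ of Lemma \ref{lem:split}.

\emph{Step 2: removing small singular values.} Write $U_j=U^++U^-$ and
$V=V^++V^-$, where $U^+$ and $V^+$ retain the singular values that are at least
$L^{\beta-c}$. This respects the block structure. A term of $VD_gU_j$ containing
$U^-$ or $V^-$ has rank at most $|F|$ and norm at most $L^{2\beta-c+o(1)}$. By
\eqref{eq:psi} and $mc\ge3$, it contributes at most $L^{2\psi-2+o(1)}|F|^2$.

Put $A=U^+(U^+)^*$ and $B=(V^+)^*V^+$. Write $A^{m/2}=\bigoplus_xa_x$ and
$B^{m/2}=\bigoplus_yb_y$. All columns of $a_x$ and $b_y$ are $c$-extremal, on
$F^\flat$ and $E^\flat$ respectively. Since $A^m\le(U_jU_j^*)^m$, Lemma
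\ref{lem:split} and \eqref{eq:balanced} give
\begin{equation}\label{eq:S}
S:=\sum_zA^m(z,z)B^m(z,z)\le2\Psi(L)|F^\flat|\cdot\Psi(L)\sum_y|F_y|^2
\le L^{2\psi+o(1)}|F|^2.
\end{equation}

\emph{Step 3: cancellation.} By the first inequality in \eqref{eq:ALT},
\begin{align*}
\|V^+D_gU^+\|_{2m}^{2m}&\le\Tr\big(A^{m/2}D_g^*B^{m/2}D_g\big)^2\\
&=\sum_{x,x',y,y'}a_x(y,y')\,b_{y'}(x,x')\,a_{x'}(y',y)\,b_y(x',x)\,
e^{i(\varphi_g(x')-\varphi_g(x))(y'-y)}.
\end{align*}
For fixed $x,y,y'$ define vectors on $E^\flat$, independent of $g$, by
\[
v_{xy}(x')=b_y(x',x),\qquad
h_{xyy'}(x')=b_{y'}(x,x')\,a_{x'}(y',y)\,e^{iL^2x'(y'-y)}.
\]
The last sum is then at most
\[
\sum_{x,y,y'}|a_x(y,y')|\,
\Big|\sum_{x'}v_{xy}(x')h_{xyy'}(x')e^{i(y'-y)q_{\omega(g)}(x')}\Big|.
\]
The inner sum has modulus at most $\|v_{xy}\|\|h_{xyy'}\|$. If
$|y-y'|\ge L^{-1/8}$, the vectors $(y'-y)\omega(g)$ are $L^{5/8}$-separated, and
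Proposition \ref{prop:quad} gains a factor $L^{-c}$ on average over $g$. Direct
summation gives
\[
\sum_{x,y,y'}|a_x(y,y')|^2\|v_{xy}\|^2=S=\sum_{x,y,y'}\|h_{xyy'}\|^2.
\]
By \eqref{eq:noncon} for the columns of $a_x$, the terms with $|y-y'|<L^{-1/8}$
contribute at most $L^{-\eta/8}S$ to the left side. Cauchy--Schwarz now gives
\[
\avg_g\|V^+D_gU^+\|_{2m}^{2m}\le(L^{-c}+L^{-\eta/16})S\le2L^{-c}S.
\]
With \eqref{eq:S} this proves the proposition.
\end{proof}

\subsection{Separation of the pieces}

Let $E\subset g\Lambda\cap[-2,2]$ be $R$-admissible, with $g\in\K\cap\G$, and
split it. For $x\in E^\flat$ let $n_x\in\SL$ be the map $u\mapsto x+u/R_2$. By
Lemma \ref{lem:compact} there is $\gamma^{(x)}\in\Gamma$ with
$g_x:=n_x^{-1}g\gamma^{(x)}\in\K\cap\G$. Note that $E_x\subset g_x\Lambda\cap[-1,1]$.

\begin{lem}\label{lem:sep}
For large $R_2$, a disc of radius $1/R_2$ contains $w(g_x)$ for $O(1)$ points
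$x\in E^\flat$.
\end{lem}

\begin{proof}
Fix one such $x$ and let $x'$ be another. The matrix $k=g_{x'}g_x^{-1}$ is bounded
and has bottom row $(0,1)+O(1/R_2)$. Therefore
\[
g\gamma^{(x')}(\gamma^{(x)})^{-1}g^{-1}=n_{x'}kn_x^{-1}
=\begin{pmatrix}1&x'\\0&1\end{pmatrix}
\begin{pmatrix}k_{11}&k_{12}/R_2\\R_2k_{21}&k_{22}\end{pmatrix}
\begin{pmatrix}1&-x\\0&1\end{pmatrix}
\]
is bounded. As $\Gamma$ is discrete, there are $O(1)$ possibilities for this
matrix. It maps $x$ to $x'+k(0)/R_2=x'+O(1/R_2)$. Since $E^\flat$ is
$R_2^{-1}$-separated, each possibility allows $O(1)$ points $x'$.
\end{proof}

\subsection{Conclusion}

Let $R$ be large and let $E,F$ be $R$-admissible. Translate $E$ so that $0\in E$.
By Lemma \ref{lem:compact} we are in the setting of Lemma \ref{lem:sep}. Split
with $R_1=R^{2/3}$ and $R_2=R^{1/3}$, the splitting of $F$ being balanced. Put
$c'=\frac c6(8/9)^J$, and call $x\in E^\flat$ \emph{heavy} if
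\[
T_{R_1}(E_x,F^\flat)\ge R^{-c'}R_1^\psi|F^\flat|^2.
\]

\emph{We claim that fewer than $R_2^\eta$ points are heavy.} Let $W$ be the set of
$w(g_x)$ with $x$ heavy, and put $\varrho_j=R_2^{-(8/9)^j}$. Suppose that for some
$1\le j\le J$, a disc of radius $\varrho_j$ contains at least $\varrho_j^{-\eps}$
points of $W$ that are $\varrho_{j-1}$-separated. Take $L=1/\varrho_j$. Then
$L^{-9/8}=\varrho_{j-1}$, $L^2\le R_1$ and $L^{-c}\le R^{-2c'}$. Proposition
\ref{prop:avg}, applied at scale $R_1$ to the corresponding sets $E_x$ and to
$F^\flat$, contradicts their heaviness.

So for each $j$, the part of $W$ in a disc of radius $\varrho_j$ is covered by
$\varrho_j^{-\eps}\le R_2^{8\eps/9}$ discs of radius $\varrho_{j-1}$. The bounded
set $W$ is covered by $O(R_2^{\eta/2})$ discs of radius $\varrho_J$. Hence it is
covered by $O(R_2^{\eta/2+8J\eps/9})=O(R_2^{17\eta/18})$ discs of radius $1/R_2$.
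The claim follows from Lemma \ref{lem:sep}.

Let $E'$ be the union of the heavy cells, and let $E''=E\setminus E'$. By the
claim and \eqref{eq:sub}, $N_R(E')\le R^{\beta-\eta/6+o(1)}$. So \eqref{eq:psi} and
$m\eta\ge96$ give
\[
T_R(E',F)\le|F|R^{2m\beta-m\eta/3+o(1)}\le R^{\psi-1}|F|^2.
\]
By \eqref{eq:schatten} and \eqref{eq:balanced},
$T_R(E'',F)\le R^{\psi-c'/2+o(1)}|F|^2$. Thus $\Psi(R)\le R^{\psi-c'/2+o(1)}$,
contrary to the definition of $\psi$. This proves Theorem \ref{thm:fup}. \qed

\section{Proof of Theorem \ref{thm:high} about high frequency resonances}
\label{sec:high}

Let $s$ satisfy $\sigma\le\re s\le\delta$, with $t=\im s$ large in modulus, and
suppose $\LL_{s,\rho}f=f$. We show that $f=0$. Put $R=|t|^{1/2}$ and $\tau=1/R$,
and fix $0<\eps<\sigma-\delta/2$. Let $\Xi$ be a maximal $\tau^2$-separated subset
of $\Lambda$. For $p\in\Xi$ put
\[
\mu(p)=\max_{|z-p|\le C_1\tau^2}\|f(z)\|,
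\]
where $C_1=C_1(\Gamma)$ is chosen below. Take a maximal $\tau$-separated subset
$\Xi^\flat\subset\Xi$, and partition $\Xi$ into cells $\Xi_x$ lying within
distance $\tau$ of the points $x\in\Xi^\flat$.

Fix $x\in\Xi^\flat\cap D_b$. For $\ba\in\W(\tau,b)$ choose $p(\ba,x)\in\Xi$ within
$\tau^2$ of $\gamma_\ba x\in\Lambda$. By \eqref{eq:deriv} we can choose $C_1$ so
that $|\gamma_\ba(x+\tau w)-p(\ba,x)|\le C_1\tau^2$ for all complex $|w|\le4$.

Put $y_\ba=2/(x-\gamma_\ba^{-1}\infty)$. The point $\gamma_\ba^{-1}\infty$ lies in
$I_{\bar\ba}$. This interval has length $\asymp\tau$, meets $\Lambda$, and lies in
a disc other than $D_b$. So the $y_\ba$ are bounded. They lie within $O(\tau)$ of
$g\Lambda$, where $g(u)=2/(x-u)$ belongs to $\G$. By bounded overlap, an interval
of length $\tau$ contains $O(1)$ of them. Since $|s|\tau^2=O(1)$, we have for
$|w|\le4$
\[
\gamma_\ba'(x+\tau w)^s=\gamma_\ba'(x)^s(1+\tau y_\ba w/2)^{-2s}
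=\gamma_\ba'(x)^se^{-it\tau y_\ba w}e^{O(1)}.
\]
Thus \eqref{eq:refined} reads
$f(x+\tau w)=\sum_\ba e^{-it\tau y_\ba w}G_\ba(w)$, where $G_\ba$ is holomorphic
and $\|G_\ba(w)\|\lesssim\tau^\sigma\mu(p(\ba,x))$ on $|w|\le4$. By Cauchy's
estimates,
\begin{equation}\label{eq:taylor}
f(x+\tau w)=\sum_{j\ge0}w^j\sum_\ba e^{-it\tau y_\ba w}G_{\ba,j},\qquad
\|G_{\ba,j}\|\lesssim4^{-j}\tau^\sigma\mu(p(\ba,x)).
\end{equation}

For $p\in\Xi_x$ let $x+\tau w_p$ be a point where $\mu(p)$ is attained. Then
$|w_p|\le2$ and $w_p=(p-x)/\tau+O(1/R)$. The points $(p-x)/\tau$ form an
$R$-admissible set. Up to errors $O(1/R)$ and bounded repetition, the $y_\ba$ lie
in a union of $O(1)$ sets that are $R$-admissible. Since $t\tau=\pm R$, Theorem
\ref{thm:fup} and Lemma \ref{lem:multiplier} show that the matrix
$(e^{-it\tau y_\ba w_p})_{p,\ba}$ has norm $O(R^{\delta/2+\eps})$. Tensoring with
the identity of $V$ does not change this norm. So \eqref{eq:taylor} gives
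\[
\sum_{p\in\Xi_x}\mu(p)^2\lesssim R^{\delta+2\eps-2\sigma}
\sum_{\ba\in\W(\tau,b)}\mu(p(\ba,x))^2.
\]

Each $p\in\Xi$ equals $p(\ba,x)$ for $O(1)$ pairs. Indeed $\gamma_\ba x\in I_\ba$,
so bounded overlap leaves $O(1)$ words $\ba$. For each of them, \eqref{eq:deriv}
and the separation of $\Xi^\flat$ leave $O(1)$ points $x$. Summing over $x$ gives
\[
\sum_{p\in\Xi}\mu(p)^2\le CR^{\delta+2\eps-2\sigma}\sum_{p\in\Xi}\mu(p)^2,
\]
with $C$ independent of $s$ and $\rho$. If $|t|\ge T(X,\sigma)$, this forces
$\mu=0$. Then $f$ vanishes on an open subset of every $D_b$, so $f=0$. \qed

\section{The expected number of large singular values}\label{sec:prob}

\subsection{Statement of the probabilistic estimate}

\begin{prop}\label{prop:prob}
Let $k\ge1$ and $\sigma>\max(\delta/2,\delta_k)$, and let $\Q$ be a compact subset
of $\{\re s\ge\sigma\}$. There are $\ell\ge1$ and random integers $Y_n\ge0$, with
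$\E Y_n=O(n^{-k})$, such that for every $s\in\Q$ the operator
$\LL_{s,\rho_n^0}^\ell$ is the sum of an operator of norm at most $3/4$ and an
operator of rank at most $Y_n$.
\end{prop}

We use two known results. The \emph{primitivity rank} $\pi(\gamma)$ is the least
rank of a subgroup of $\Gamma$ that contains $\gamma$ but has no basis containing
$\gamma$. It is $\infty$ if there is no such subgroup, and $\pi(\mathrm{id})=0$.
The first result is from \cite{Pud}; see \cite[\S5.2]{MN20}.

\begin{thm}[Puder]\label{thm:puder}
If $\gamma\ne\mathrm{id}$ has word length $t$, then
$\E\Tr\rho_n^0(\gamma)=\sum_{j\ge0}e_j(\gamma)n^{-j}$ for large $n$, where
$|e_j(\gamma)|\le t^{2j+2}+1$, and $e_j(\gamma)=0$ for $j<\pi(\gamma)-1$.
\end{thm}

The second is \cite[Thm.~7.1]{CGTV}, together with a lemma from \cite[\S4]{CGTV}.

\begin{thm}[Chen--Garza-Vargas--Tropp--van Handel]\label{thm:cgtv}
Let $P\in M_d(\C)\otimes\C[\Gamma]$ be self-adjoint. There are compactly supported
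distributions $\nu_j$ on $\R$, for $j\ge-1$, such that for all smooth $h$ and all
$k\ge1$
\[
\E\Tr h(P(\rho_n^0))=\sum_{j=-1}^{k-1}\nu_j(h)n^{-j}+O_{P,h,k}(n^{-k}).
\]
The support of $\nu_j$ lies in $[-\varrho,\varrho]$, where
$\varrho=\limsup_{p\to\infty}|\nu_j(x^p)|^{1/p}$.
\end{thm}

\subsection{Counting words of small primitivity rank}

The next lemma is a weighted analogue of Puder's count \cite{Pud}, and starts from
his observation that every edge is crossed twice.

\begin{lem}\label{lem:count}
If $\sigma>\max(\delta/2,\delta_k)$, then
$\sum_{\pi(\gamma_\ba)\le k}\Up_\ba^\sigma<\infty$.
\end{lem}

\begin{proof}
Let $\gamma_\ba\ne\mathrm{id}$ be a non-primitive element of a subgroup $H$ of
rank at most $k$. The word $\ba$ labels a reduced closed path in the Stallings
core graph of $H$. Replace the graph by the subgraph traced by this path. This
replaces $H$ by a free factor, in which $\gamma_\ba$ is still non-primitive. Every
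edge is now crossed at least twice. Indeed, an edge crossed once is
non-separating, and a spanning tree avoiding it gives a basis in which one
generator occurs exactly once in $\gamma_\ba$; then $\gamma_\ba$ is primitive.

Call the base point and the vertices of degree at least three \emph{nodes}. They
divide the graph into $l\le3k$ \emph{arcs}. The graph is determined by one of
finitely many shapes and by the words $\bu_1,\dots,\bu_l$ labelling the arcs. For
a reduced path, write $\Up$ for the weight of its label.

\emph{We claim that the sum of $\Up^\sigma$ over all reduced paths between nodes is
bounded independently of the graph.} Fix $\sigma'\in(\delta_k,\sigma)$. For an
oriented arc $\alpha$, let $\mathcal C_\alpha$ be the set of reduced closed paths
that begin with $\alpha$ and can be followed by $\alpha$ without backtracking. Let
$S_j$ be the sum of $\Up^{\sigma'}$ over those of length $j$. Concatenations of
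$p$ such paths have distinct reduced labels, all in one conjugate of $H$. Since
$\sigma'>\delta(H)$, \eqref{eq:mult} shows that $(S_j/C)^p$ is bounded in $p$,
with $C$ independent of the graph. Hence $S_j\le C$, and
\[
\sum_{\mathcal C_\alpha}\Up^\sigma\lesssim\sum_j\theta^{j(\sigma-\sigma')}\lesssim1.
\]
Given any reduced path between nodes, cut it at the last occurrence of its first
oriented arc, and repeat on what follows that occurrence. This writes it as
$c_1\alpha_1\cdots c_p\alpha_p$, with distinct oriented arcs $\alpha_i$ and with
each $c_i$ empty or in $\mathcal C_{\alpha_i}$. Since $p\le6k$, the claim follows
from \eqref{eq:mult}.

Now mark two crossings of each arc in the path of $\ba$. There are boundedly many
orders and orientations for the marked crossings, and the rest of the path
consists of $2l+1$ paths between nodes. By the claim and \eqref{eq:mult}, a given
graph contributes $O(\prod_i\Up_{\bu_i}^{2\sigma})$. This is summable over the
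labels because $2\sigma>\delta$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:prob}}

Fix $\sigma'$ with $\max(\delta/2,\delta_k)<\sigma'<\sigma$. By \eqref{eq:power}
and \eqref{eq:mult} there is $C$, independent of $\ell$, such that
$\|K_{\ba,s}\|\le C\min(\Up_\ba,\Up_{\bar\ba})^\sigma$ for $s\in\Q$. Define
functions on $\Gamma$ by
\[
f(\gamma_\ba)=C\Up_\ba^\sigma1_{|\ba|=\ell},\qquad
\Phi(\gamma_\ba)=\Up_\ba^{\sigma'}.
\]
Given $\ba\in\W_\ell$ and a word $\bb$, write $\ba=\bu\bv$ and $\bb=\bu\bw$, where
$\bu$ is the longest common prefix. The reduced word of
$\gamma_\ba^{-1}\gamma_\bb$ is $\bar\bv\bw$. So \eqref{eq:mult} gives
\[
(f*\Phi)(\gamma_\bb)\lesssim\Phi(\gamma_\bb)\sum_{j=0}^\ell
\theta^{j(\sigma-\sigma')}\sum_{\bv\in\W_{\ell-j}}\Up_\bv^{\sigma+\sigma'}.
\]
The double sum tends to $0$ as $\ell\to\infty$, because $\sigma+\sigma'>\delta$.
Fix $\ell$ with $f*\Phi\le\Phi/4$. Since $\Phi(\mathrm{id})=1$, induction gives
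$f^{*p}\le4^{-p}\Phi$.

Choose a fine finite net in $\Q$, and compress the $K_{\ba,s}$ at its points to a
large finite-dimensional subspace of $\mathcal H$. This gives finitely many
$Q\in M_d(\C)\otimes\C[\Gamma]$ such that every $s\in\Q$ has one with
$\|\LL_{s,\rho}^\ell-Q(\rho)\|\le1/4$ for all unitary $\rho$. Let $Y_n$ be the
total number of singular values at least $1/2$ of the matrices $Q(\rho_n^0)$. It
remains to bound $\E Y_n$.

Apply Theorem \ref{thm:cgtv} to $P=Q^*Q$. The coefficients of $Q$ and $Q^*$ are
bounded in norm by $f$. So the coefficient of $\gamma$ in $P^p$ has norm at most
$16^{-p}\Phi(\gamma)$, and it vanishes if $\gamma$ has length above $2\ell p$. For
$j\le k-1$, Theorem \ref{thm:puder} shows that only elements with
$\pi(\gamma)\le k$ contribute to $\nu_j(x^p)$. Hence Lemma \ref{lem:count} gives
\[
|\nu_j(x^p)|\lesssim p^{2k}16^{-p}\sum_{\pi(\gamma)\le k}\Phi(\gamma)
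\lesssim p^{2k}16^{-p}.
\]
These $\nu_j$ are therefore supported in $[-\frac1{16},\frac1{16}]$. Take a smooth
$h\ge0$ that vanishes near this interval and equals $1$ on $[\frac14,\infty)$.
Then $\E\Tr h(P(\rho_n^0))=O(n^{-k})$. Summing over the finitely many $Q$ gives
$\E Y_n=O(n^{-k})$. \qed

\section{Proof of Theorems \ref{thm:main} and \ref{thm:stair}}\label{sec:end}

Let $\max(\delta/2,\delta_k)<\sigma\le\delta$; for $\sigma>\delta$ there is
nothing to prove. Take $T\ge1$ as in Theorem \ref{thm:high}, and apply Proposition
\ref{prop:prob} to $\Q=[\sigma,\delta+2]+i[-T,T]$.

\subsection{The upper bound}

Every new resonance with $\re s\ge\sigma$ lies in $\Q$. If $Y_n=0$, then
$\|\LL_{s,\rho_n^0}^\ell\|\le3/4$ on $\Q$, so there is none. Hence
$p_n(\sigma)\le\E Y_n=O(n^{-k})$. Since $\delta_1=0$, the case $k=1$ is Theorem
\ref{thm:main}.

\subsection{The lower bound}

Assume also that $\sigma<\delta_{k+1}$. Choose $H\le\Gamma$ of rank $k+1$, and
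$\sigma'$, with $\sigma<\sigma'<\delta(H)$.

Let $Z_n$ count the label-preserving embeddings of the core graph of $H$ in the
Schreier graph of $\phi_n$. A fixed folded labelled graph with Euler
characteristic $\chi$ has $(1+o(1))n^\chi$ embeddings in expectation. So
$\E Z_n\sim n^{-k}$. A union of two copies of the core graph has $\chi\le-k$,
because it is either disjoint, or connected and of rank at least $k+1$. So
$\E Z_n^2\lesssim n^{-k}$, and Cauchy--Schwarz gives $\PP(Z_n>0)\gtrsim n^{-k}$.

If $Z_n>0$, then $\phi_n(H)$ has a common fixed point. By Markov's inequality,
there is a constant $M$ such that, with probability $\gtrsim n^{-k}$,
\begin{equation}\label{eq:event}
\phi_n(H)\text{ fixes some }v_n\in\{1,\dots,n\},\quad\text{and}\quad Y_n\le M.
\end{equation}
The next lemma therefore completes the proof of Theorem \ref{thm:stair}.

\begin{lem}
For large $n$, every $\phi_n$ satisfying \eqref{eq:event} has a new resonance in
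$\Q$.
\end{lem}

\begin{proof}
Suppose not. Then along a sequence $n\to\infty$ there are $\phi_n$ satisfying
\eqref{eq:event} for which $1-\LL_{s,\rho_n^0}$ is invertible throughout $\Q$.

We first bound the inverses. Fix a free ultrafilter on the sequence, and let
$\LL_s$ be the ultraproduct of the $\LL_{s,\rho_n^0}$, acting on the Hilbert space
ultraproduct. It is entire in $s$, since the bounds in \eqref{eq:power} are
uniform in $\rho$. For $s\in\Q$, the operator $\LL_s^\ell$ is the sum of one of
norm at most $3/4$ and one of rank at most $M$. So $1-\LL_s^\ell$, and hence
$1-\LL_s$, is Fredholm. For $\re s>\delta$, the operator $1-\LL_s$ is invertible by
\eqref{eq:power}. By the analytic Fredholm theorem, it is invertible outside a
discrete subset of the interior of $\Q$.

Choose a rectangle $\Q'$ in the interior of $\Q$ whose boundary avoids this subset
and whose interior contains $[\sigma',\delta+1]$. At each point of $\partial\Q'$,
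the least singular value of $1-\LL_{s,\rho_n^0}$ has a positive limit along the
ultrafilter. These singular values are uniformly Lipschitz in $s$. So along a
subsequence the inverses are uniformly bounded on $\partial\Q'$. By the maximum
principle they are uniformly bounded on $\Q'$.

Since $\sigma'<\delta(H)$, there is a letter $b$ for which the sum of
$\Up_\ba^{\sigma'}$ over $\gamma_\ba\in H$ with $\ba\to b$ diverges. Fix
$x\in D_b\cap\R$. Let $\mathbf e_n$ be the projection of the basis vector at $v_n$
onto the vectors of sum zero. The holomorphic functions
\[
F_n(s)=\big\langle\big[(1-\LL_{s,\rho_n^0})^{-1}(1\otimes\mathbf e_n)\big](x),
\mathbf e_n\big\rangle
\]
are uniformly bounded on $\Q'$. For $\re s>\delta$, the Neumann series gives
\[
F_n(s)=\sum_{\ba\to b}\Big(1_{\phi_n(\gamma_\ba)v_n=v_n}-\frac1n\Big)\gamma_\ba'(x)^s.
\]
Pass to a subsequence along which $F_n$ converges in the interior of $\Q'$ and each
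indicator converges to some $\chi_\ba\in\{0,1\}$. Then
$\sum_{\ba\to b}\chi_\ba\gamma_\ba'(x)^s$ is a Dirichlet series with non-negative
coefficients, whose sum continues holomorphically to a neighborhood of
$[\sigma',\infty)$. By Landau's theorem it converges at $\sigma'$. But
$\chi_\ba=1$ whenever $\gamma_\ba\in H$, so it diverges there by \eqref{eq:deriv}.
This is a contradiction.
\end{proof}

\end{document}
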